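\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{thm}{section}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ul}{\underline}
\newcommand{\eps}{\varepsilon}
\newcommand{\sL}{\mathsf{L}}

\begin{document}

\title{The least degree of the $p$-division field of an abelian surface
with quaternionic multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
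\maketitle

\begin{abstract}
Fix an indefinite quaternion division algebra $B$ over $\Q$. We show that if
an abelian surface with multiplication by $B$ has all its points of prime order
$p$ defined over a number field $K$, then $[K:\Q]\geq c(B,\eps)p^{2-\eps}$.
The constant does not depend on the surface or on the field, and the exponent
$2$ is best possible. Equivalently, the least degree of a point on the
Shimura curve of full level $p$ attached to $B$ is $p^{2+o(1)}$.

The proof compares two properties of the N\'eron--Tate pairing between a point
and the Hecke translates of its conjugates: a one-sided bound from
Arakelov theory, and linear relations from Kato's theorem.
\end{abstract}

\noindent
{\bf keywords:}
torsion points, Shimura curves, QM-abelian surfaces, heights

\section{Introduction}

Let $p$ be a prime number, and let $E$ be an elliptic curve over a number
field $K$ with $E[p]\subseteq E(K)$. The Weil pairing shows that
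$K\supseteq\Q(\mu_p)$, so $[K:\Q]\geq p-1$. Merel \cite{Me2} studied whether
$K$ has to be larger than this, and it has to be when $5<p<1000$
(see \cite{Me2}, \cite{MS}, \cite{R}). The smallest known examples for large $p$ come from
complex multiplication (CM), and have degree of order $p^2$. They are nearly
optimal among CM curves (see \cite{CP}), and among curves with good reduction
everywhere (see \cite{HS}). So one expects the following.
\begin{description}
\item
\textit{Full $p$-torsion requires a field of degree about $p^2$,
however the abelian variety is chosen.}
\end{description}

We prove this for abelian surfaces with quaternionic multiplication (QM) by a given
algebra. Throughout the article we fix
\begin{itemize}
\item $B$: an indefinite quaternion division algebra over $\Q$,
\item $D$: the discriminant of $B$,
\item $\cO$: a maximal order of $B$.
\end{itemize}

\begin{thm}
\label{main}
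For every $\eps>0$ there is a constant $c(B,\eps)>0$ with the following
property. Let $A$ be an abelian surface over a number field $K$ such that $B$
embeds in $\End(A_{\overline K})\otimes\Q$, and let $p$ be a prime number. If
$A[p]\subseteq A(K)$, then
$$[K:\Q]\geq c(B,\eps)\,p^{2-\eps}.$$
\end{thm}

Thus, for any such $A$ over a field $K$ of degree $d$, the image of the mod $p$
Galois representation has order at least $c(B,\eps)p^{2-\eps}/d$. In particular, if $A[p]$ is
rational over $K(\mu_p)$, then $p\ll_{B,\eps}d^{1+\eps}$.

For $p\nmid 6D$, let $M^B_p$ be the fine moduli scheme over $\Q$ of triples
$(A,i,\alpha)$, where
\begin{itemize}
\item $A$ is an abelian surface,
\item $i:\cO\to\End(A)$ is a ring homomorphism, and
\item $\alpha:\cO/p\cO\to A[p]$ is an $\cO$-linear isomorphism.
\end{itemize}
This is the \textit{Shimura curve of full level $p$}. It is smooth and
projective, and $\Gal(\Q(\mu_p)/\Q)$ permutes its $p-1$ geometric components
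simply transitively. We deduce Theorem \ref{main} from the next statement,
which also shows that the exponent cannot be improved.

\begin{thm}
\label{main'}
Let $m(B,p)$ be the least degree over $\Q$ of a closed point of $M^B_p$. Then
$$p^{2-\eps}\ll_{B,\eps}m(B,p)\ll_B p^2.$$
\end{thm}

We know of no published bound of the form $[K:\Q]\gg p^{1+c}$, with $c>0$,
that is uniform in $A$. QM-abelian surfaces have potentially good
reduction everywhere, but the resulting local bounds for their torsion are
exponential in the degree (see \cite{CX}), and the method of \cite{HS} is
specific to dimension one. Bounds obtained by transcendence methods,
as in \cite{Mas}, depend on $A$. Uniformity statements deduced from the
Bombieri--Lang conjecture, as in \cite{T} for elliptic curves, do not control
the dependence on the degree. Note that our proof gives no explicit value of
$c(B,\eps)$, and does not treat a single point of order $p$.

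In \S\ref{sec:green}, \S\ref{sec:theta} and \S\ref{sec:hecke} we collect the tools.
Points without CM are treated in \S\ref{sec:noncm}, and CM points in \S\ref{sec:cm}.
Here is an outline. Let $x$ be a non-CM point of degree at most $p^{2-\delta}$,
and let $E$ be the sum of its conjugates. Then $x$ has large height. Apart from
a small error, the N\'eron--Tate pairing of $x$ with any other point is
non-positive. By Kato's theorem, the class of $E$ involves only newforms whose
central $L$-value vanishes, and the functional equation turns this into linear
relations among the pairings of $x$ with the divisors $T_nE$. Together with the
signs, these relations force all the higher differences of a certain distribution
function to be non-negative. Arguing as in Bernstein's theorem on absolutely
monotone functions \cite{Be}, we find that the height of $x$ must be cancelled
by the terms with $n=p^{o(1)}$ alone. A determinant of theta functions shows
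that those terms are too small.

Summing the conjugates of a point and using quotients of rank zero is the method of Mazur,
Kamienny and Merel (see \cite{Me1}, and \cite{Me2} for the use of Kato's
theorem). Their formal immersions need a cusp, which $M^B_p$ lacks. Parent
\cite{Pa} combined rank zero quotients with Arakelov theory to bound heights
of quadratic points on $X_0(p)$. Our one-sided bound is a form of
Mumford's inequality \cite{Mu}; for bounds on Green functions by means of the
spectral gap, see \cite{Br}. Proposition \ref{pair} is an arithmetic
counterpart of an inequality of Hwang and To \cite{HT}.

\subsection*{Notation}

From now on $p$ is sufficiently large. The letter $C$ denotes positive constants.
These, and the implied constants, depend only on $B$ unless otherwise stated.
\begin{itemize}
\item $M^B$: the coarse moduli scheme of pairs $(A,i)$,
\item $X$: a component of $M^B_p$ over $\Qb\subseteq\C$,
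\item $G:=\mathrm{SL}_2(\F_p)/\{\pm1\}$, which acts on $X$ with quotient $M^B_{\Qb}$,
\item $\bar y\in M^B$: the image of $y\in X$,
\item $\lambda$: the determinant of the Hodge bundle, with the metrics that
define the stable Faltings height $h_F$,
\item $h(y):=\max(1,h_F(A))$ for $y=(A,i,\alpha)$,
\item $\sum_v$: the sum over the places of a sufficiently large number field
$F$, with weights $[F_v:\Q_v]/[F:\Q]$, where $|\cdot|_v$ extends a standard
absolute value of $\Q$,
\item $\epsilon_v$: the number $1$ if $v\mid pD\infty$, and $0$ otherwise.
\end{itemize}
A power of $\lambda$ descends to an ample line bundle on $M^B$. The
Kodaira--Spencer map identifies $\lambda$ with $\Omega^1$ on the moduli stack
over $\Z[1/D]$ (see \cite[\S3]{KRY}). We fix an element of $\cO$ with square $-D$.
It determines a principal polarization $\Theta$ on each $(A,i)$. An $\cO$-linear
isogeny has degree $n^2$ for some integer $n\geq1$, called its \textit{norm}, and
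pulls back $\Theta$ to $n\Theta$. If $A$ over $\Qb$ has no CM, then it is
simple and $\End_{\cO}(A)=\Z$.

\section{Green functions}
\label{sec:green}

For each place $v$, define a probability measure $\mu_v$ on the complex or
Berkovich analytic curve $X_v$ as follows.
\begin{itemize}
\item $v\mid\infty$: the normalized hyperbolic measure.
\item $v\nmid D\infty$: the normalized pullback of the Dirac mass at the point
$\zeta$ given by the generic point of the special fiber of the smooth model of $M^B$.
\item $v\mid D$: the uniform measure on the vertices of the dual graph of the
\v Cerednik--Drinfeld model of $X$ (see \cite{BC}).
\end{itemize}
Let $g_v(y,z)$ be the symmetric Green function of $\mu_v$, with singularity
$-\log|t(z)|_v$ for a local parameter $t$ at $y$, and with
$\int g_v(y,\cdot)\,d\mu_v=0$. These functions metrize the line bundle of the
diagonal of $X\times X$. Let $(y,z)$ be the resulting height. Then
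$(y,z)=\sum_v g_v(y,z)$ for $y\ne z$, and $-(y,y)$ is the arithmetic degree of
$\Omega^1_y$ for the norms $\|dt\|=\lim_{z\to y}|t(z)|_ve^{g_v(y,z)}$.

The image of $\mu_v$ on $M^B$ is independent of $p$. Define $\bar g_v$ and
$(\bar y,\bar z)$ from it in the same way. Then $(\bar y,\bar z)$ is a fixed Weil
height, so it is $O(h(y)+h(z))$, and
\begin{equation}
\label{sumG}
\sum_{\gamma\in G}g_v(y,\gamma z)=\bar g_v(\bar y,\bar z).
\end{equation}
Let $[y]:=y-(\sharp G)^{-1}\sum_{\gamma\in G}\gamma y$, and let $\la y,z\ra$ be the
N\'eron--Tate pairing of $[y]$ and $[z]$. On divisors of degree zero, this
pairing is the negative of the bilinear extension of $(\ ,\ )$ (the theorem of
Faltings and Hriljac; see \cite{Z}). Since $\sharp G\asymp p^3$, we obtain
\begin{equation}
\label{NT}
\la y,z\ra=-(y,z)+\frac{(\bar y,\bar z)}{\sharp G}
=-(y,z)+O\Bigl(\frac{h(y)+h(z)}{p^3}\Bigr).
\end{equation}
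For $y\ne z$, define $\delta_v(y,z)\geq0$ as follows.
\begin{itemize}
\item $v\mid\infty$: $\max(0,-\log\rho)$, where $\rho$ is the hyperbolic distance in $X_v$.
\item $v\nmid\infty$: the largest value of $-\log|a|_v$, for $a\in\cO_{F_v}$, such
that the triples $y,z$ are isomorphic over $\cO_{F_v}/a$. Here $F$ is so large that both have good reduction,
and $\alpha$ is viewed as a map to the group of sections.
\end{itemize}

\begin{prop}
\label{green}
\begin{enumerate}[\upshape (1)]
\item $g_v\geq -C\epsilon_v p^{-3}\log p$.
\item $g_v(y,z)\leq\delta_v(y,z)+C\epsilon_v\log p$ for $y\ne z$.
\item $(y,y)\leq -h(y)+C\log p$.
\end{enumerate}
\end{prop}

\begin{proof}
We first prove (1) and (2). If $v\nmid pD\infty$, then $X$ has a smooth model
representing the moduli problem, and $g_v=\delta_v$.

[Case $v\mid\infty$].
Let $K_t$ be the heat kernel of $X_v$, and let $V\asymp p^3$ be the area. Then
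$g_v=2\pi\int_0^\infty(K_t-1/V)\,dt$. The injectivity radius is bounded below,
and the first non-zero eigenvalue is at least $3/16$ by Selberg's theorem and
\cite{JL}. Hence $|K_t-1/V|\ll e^{-3t/16}$ for $t\geq1$. Using this for
$t\geq16\log p$, and $K_t\geq0$ for smaller $t$, we get (1). Since
$2\pi\int_0^1K_t\,dt=\delta_v+O(1)$, we also get (2).

[Case $v\mid l$, where $l\mid D$].
The dual graph is a connected $(l+1)$-regular Ramanujan graph with $\asymp p^3$
vertices and edges of length $\log l$ (see \cite{BC}, \cite[Chapter 7]{Lu}).
The same argument, with the heat kernel of the graph, shows that its Green function lies between
$-Cp^{-3}\log p$ and $C$ on the vertices. Such bounds then hold on the edges too.
Now $g_v(y,z)$ is the sum of a value of this function and of the normalized intersection
number of $y,z$ on the minimal regular model over $\cO_{F_v}$. The latter lies in
$[0,\delta_v(y,z)]$, because that model maps to the moduli scheme.

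[Case $v\mid p$].
The reduction of $A$ at $\zeta$ is ordinary. The points of $X_v$ above $\zeta$
are indexed by the $p+1$ submodules $N\subseteq\cO/p\cO$ of order $p^2$: at $\zeta_N$, the subgroup
$\alpha(N)$ reduces to the kernel of Frobenius. As for modular curves, this follows from
Serre--Tate theory and the irreducibility of the Igusa curve (see
\cite[\S13.7]{KM}, \cite{Bu}).

Let $j,j_N:X\to M^B$ send $y$ to $A$, $A/\alpha(N)$ respectively. Both have degree
$\sharp G$. They have the same fiber over $\zeta$, since a point maps to $\zeta$ exactly when the
reduction has transcendental moduli. At $\zeta_N$, the local degree of $j_N$ is
$p$ times that of $j$. The stabilizer of $N$ is transitive on the
other $p$ points. Therefore
$$j_N^*\delta_\zeta-j^*\delta_\zeta=\sharp G\,(1-1/p)(\delta_{\zeta_N}-\mu_v),$$
where $\delta_\zeta$ is the Dirac mass. The isogeny $A\to A/\alpha(N)$ induces
an isomorphism $j_N^*\lambda\to j^*\lambda$, and the logarithm of its norm takes values in
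$[-2\log p,0]$. The Laplacian of this function is the above measure multiplied by
$\pm\deg_{M^B}\lambda$. Hence $|g_v(\zeta_N,\cdot)|\ll p^{-3}\log p$. The
function $g_v(y,\cdot)$ attains its minimum at some $\zeta_N$, so (1) follows.

The automorphism group of the reduction of $(A,i)$, taken modulo $\pm1$, is cyclic of order
$e\leq3$. Choose a coordinate $t$ on the universal deformation on which it
acts linearly, and let $t_0$ correspond to $A$. Over the disc
$|t-t_0|\leq|p|^3$, we can extend $\alpha$ to a level structure
$\alpha_t\equiv\alpha\bmod (t-t_0)/p$. Indeed, lift a $p$-torsion point to a section $P$,
and subtract the quotient of $pP$ by $p$ in the formal group.

This embeds the disc in $X_v$. To see this, note that an isomorphism between the
triples at $t,t'$ gives an automorphism $u$ of $(A,i)$ modulo $p^2$ which fixes
$\alpha$. If $u\ne1$, then $u-1$ is an isogeny of degree at most $16$, so
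$\alpha\equiv0\bmod p^2$. This is impossible, so $u=1$ and $t=t'$.

Let $\zeta'$ be the boundary point of the disc. Since $t^e$ is a coordinate on
the residue disc of $M^B$, we have $\bar g_v(\bar y,\bar\zeta')\leq3e\log p$. By
(\ref{sumG}) and (1), $g_v(y,\zeta')\leq C\log p$. As $g_v(y,\cdot)$ is subharmonic
away from $y$, we get $g_v(y,z)\leq C\log p$ outside the disc, and
\begin{equation}
\label{disc}
g_v(y,z)\leq-\log|t(z)-t_0|+C\log p
\end{equation}
inside it. This proves (2).

(3) Let $t$ be a local parameter at $y$ such that $dt$ has $v$-adic norm $1$ as
an element of $\lambda_y$. For $v\nmid p$ and $z$ close to $y$, we have
$\delta_v(y,z)=-\log|t(z)|_v+O(\epsilon_v)$. The error is uniform in $p$
because, away from $p$, the model of $X$ is \'etale over the fixed proper stack of level one.
By (2) and (\ref{disc}), the norm on $\Omega^1_y$ defined by $g_v$ is at most
$p^{C\epsilon_v}$ times the norm of $\lambda_y$, for every $v$. Taking degrees
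gives (3).
\end{proof}

By (\ref{NT}) and Proposition \ref{green}, we have
\begin{equation}
\label{mumford}
\la y,z\ra\leq C\,\frac{h(y)+h(z)+\log p}{p^3}\quad(y\ne z),
\qquad
\la y,y\ra\geq\frac{h(y)}2-C\log p.
\end{equation}

\begin{lem}
\label{jensen}
Let $S$ be a section of $\lambda^k$ on $X$ with a zero of order at least $m$ at
$y$. If $z\ne y$, then
$$\log\|S(z)\|_v\leq\sup\log\|S\|_v-m\,g_v(y,z)+C\epsilon_vk\log p.$$
\end{lem}

\begin{proof}
For $v\nmid D$, the curvature of $\lambda$ is a multiple of $\mu_v$. For
$v\mid D$, this holds after a bounded change of metric made on $M^B$. Hence, if $S\neq0$,
$$\log\|S(z)\|_v=\int\log\|S\|_v\,d\mu_v-\sum_{y'\in\mathrm{div}\,S}g_v(y',z)+O(\epsilon_vk).$$
There are $O(kp^3)$ zeros. Apply Proposition \ref{green}(1) to all of them except $m$ copies of $y$.
\end{proof}

\section{Theta determinants}
\label{sec:theta}

A basis of $\cO/p\cO$ which is symplectic for the Weil pairing gives a map, defined
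over $\Q(\mu_p)$, from $X$ to the Siegel threefold of level $p$. Let $L\geq4$ be even, let
$Z$ lie in the Siegel upper half space of degree $2$, and write
$Z[n]={}^tnZn$ and $\mathbf e(t)=e^{2\pi it}$. For $\mu\in(\Z/L\Z)^2$ and
$c=(c_1,c_2)\in\Z^2\times\Z^2$, let
\begin{itemize}
\item $\theta_\mu(Z,w):=\sum_{n\equiv\mu\bmod L}\mathbf e(Z[n]/2L+{}^tnw)$,
\item $w_c(Z):=(Zc_1+c_2)/p$,
\item $\theta_{\mu,c}(Z):=\mathbf e(LZ[c_1]/2p^2)\,\theta_\mu(Z,w_c(Z))$.
\end{itemize}
The $\theta_\mu(Z,\cdot)$ form a basis of the sections of a line bundle of class $L\Theta$.
We consider determinants
$$S(Z)=\det\bigl(\theta_{\mu,c}(Z)\bigr)\quad\text{or}\quad
S(Z,Z')=\det\bigl(\theta_{\mu,c}(Z)\theta_{\mu',c}(Z')\bigr),$$
whose columns are indexed by all $\mu$, or all $(\mu,\mu')$, and whose rows are indexed by some
values of $c$. Let $2k$ be the size of the matrix, so that $2k=L^2$ or $L^4$.

\begin{lem}
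\label{theta}
Some power $S^e$ is a Siegel modular form of level $p$ and weight $ke$ in each
variable, defined over $\Q(\mu_p)$. Put $\|S\|_v:=\|S^e\|_v^{1/e}$. On $X$, or on
$X\times X$, we have $\log\|S\|_v\leq0$ for $v\nmid\infty$, and
$\log\|S\|_v\leq Ck\log k$ for $v\mid\infty$.
\end{lem}

\begin{proof}
By the theta transformation formula, each standard generator of $\mathrm{Sp}_4(\Z)$, acting in
weight $1/2$, takes the vector $(\theta_{\mu,c})_\mu$ to a root of unity times
$u(\theta_{\mu,c'})_\mu$. Here $c'$ is the transform of $c$, and $u$ is a matrix of
finite order independent of $c$. Changing $c$ modulo $p$ multiplies the vector
by a root of unity. So a power $S^e$ has level $p$. All its translates under
$\mathrm{Sp}_4(\Z)$, in each variable, are $e$-th powers of determinants whose entries are functions $\theta_{\mu,c}(Z)$ or products
$\theta_{\mu,c}(Z)\theta_{\mu',c'}(Z')$. In particular, their Fourier coefficients
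lie in $\Z[\mu_p]$.

By the $q$-expansion principle \cite[Chapter V]{FC}, $S^e$ is defined over
$\Q(\mu_p)$, and the elementary symmetric functions of its translates are integral forms
of level one. This gives the bound at the finite places. Since $M^B$ is
compact, we may take $Z,Z'$ in a fixed compact set after such a translation,
and there $\theta_{\mu,c}=O(1)$. A Galois conjugate of $S$ is a determinant of the
same kind. This gives the bound at all the infinite places.
\end{proof}

We use the following case of Philippon's zero estimate
\cite[Th\'eor\`eme 2.1]{Ph}. Let $(\mathcal A,\Theta)$ be a principally polarized
complex abelian variety of dimension $g\leq4$, and let $\Sigma\ni0$ be a finite subset. If
a non-zero section of a line bundle of class $L\Theta$ vanishes at all sums of
$g$ elements of $\Sigma$, then there is an abelian subvariety $H\ne\mathcal A$ with
\begin{equation}
\label{zero}
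\sharp\bigl((\Sigma+H)/H\bigr)\deg_\Theta H\leq C L^{g-\dim H}.
\end{equation}
The constant is absolute, since translations are given by quadratic forms in
the embedding by such a line bundle.

The first application is a bound of Masser's type \cite{Mas}. We prove it by the
method of interpolation determinants \cite{La}.

\begin{prop}
\label{height}
If $y$ is a non-CM point of $M^B_p$ of degree $d$, then $p^2\ll d\,(h(y)+\log p)$.
\end{prop}

\begin{proof}
Choose the symplectic basis so that $y$ is represented by $Z$ in the fixed compact
set. Let $\rho>0$ be a small constant, and let $\Sigma$ be the set of $w_c(Z)$ with all
coordinates of $c$ in $[-\rho p,\rho p]$. Since $A$ is simple, (\ref{zero}) allows
us to choose $L\asymp\rho^2p^2$ such that no non-zero section vanishes on
$\Sigma+\Sigma$. So there is a determinant $S(Z)\ne0$ whose rows satisfy
$|w_c(Z)|\leq C\rho$.

In two variables, fewer than $L^2/2$ monomials have degree less than $L-1$. Hence
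$t\mapsto\det(\theta_\mu(Z,tw_c(Z)))$ vanishes to order at least $L^3/4$ at $t=0$.
On $|t|=1/\rho$ its entries are at most $e^{CL}$, with $C$ independent of $\rho$. By the Schwarz lemma, if $\rho$
is small enough, then $\log\|S(y)\|_v\leq-L^3$ at the given complex place of the field of
$y$. This place has weight at least $1/d$. The product formula and Lemma \ref{theta} give
$$-\tfrac12L^2h_F(A)=\sum_v\log\|S(y)\|_v\leq-L^3/d+CL^2\log p.\qedhere$$
\end{proof}

For points $y=(A,i,\alpha)$ and $z=(A',i',\alpha')$ of $X$, let
\begin{itemize}
\item $r(y,z)$: the least positive integer $r<p$ such that there is an $\cO$-linear isogeny
$\psi:A\to A'$ of norm $r^2$ with $\psi\alpha=r\alpha'$; or $p$, if there is no such $r$.
\end{itemize}

\begin{prop}
\label{pair}
Let $y\ne z$ be non-CM points of $X$, and let $r=r(y,z)$.
\begin{enumerate}[\upshape (1)]
\item If $r\geq p^{1/4}$, then $(y,z)\leq C(h(y)+h(z)+\log p)/r$.
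\item If $r<p^{1/4}$, then $(y,z)\leq C\log p$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $L$ be the largest multiple of $4$ below $\rho r$, where $\rho>0$ is a small
constant. Let $Z,Z'$ represent $y,z$. We claim
\begin{enumerate}[\upshape (i)]
\item the rows can be chosen so that $S(Z,Z')\ne0$, and
\item $S(Z,\cdot)$ vanishes at $Z$ to order at least $kL/8$.
\end{enumerate}
Granting these, apply Lemma \ref{jensen} to $S^e(y,\cdot)$ and sum over $v$. By Lemma
\ref{theta},
$$-k(h_F(A)+h_F(A'))\leq-\tfrac18kL\,(y,z)+Ck\log p,$$
which is (1).

(i) Let $\Gamma\subseteq A\times A'$ be the image of $(\alpha,\alpha')$, a group of order $p^4$. If (i) fails,
then a non-zero section of class $L\Theta$ on $A\times A'$ vanishes on $\Gamma$.
Take $H$ as in (\ref{zero}), with $\Sigma=\Gamma$. Since $L\leq\rho p$, we have $H\ne0$. Since $A,A'$ are simple, $H$ is a simple
surface, and
$$n\deg_\Theta H\leq CL^2,\qquad\text{where } n:=[\Gamma:\Gamma\cap H].$$
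Let $b$ run through a fixed $\Z$-basis of $\cO$, acting diagonally. Then
$b\Gamma=\Gamma$ and $\deg_\Theta bH\leq C\deg_\Theta H$. The group $H\cap bH$ has at least
$p^4/n^2$ elements. If $bH\ne H$, then it is finite, of order at most $CL^4/n^2$ by
B\'ezout's theorem. This is impossible for small $\rho$. So $H$ is $\cO$-stable.
Then $n\in\{1,p^2,p^4\}$, so $n=1$ and $H[p]=\Gamma$.

The projections $\pi_1:H\to A$ and $\pi_2:H\to A'$ are $\cO$-linear isogenies. Their
norms satisfy $2(r_1+r_2)^2=\deg_\Theta H\leq CL^2$, so $r_1,r_2<r$. Since $y,z$ lie on
the same component, $\alpha'\alpha^{-1}$ preserves the Weil pairing. Hence
$r_1\equiv r_2\bmod p$, and so $r_1=r_2$. Then $\psi:=\pi_2\circ(r_1\pi_1^{-1})$ has norm $r_1^2$
and satisfies $\psi\alpha=r_1\alpha'$. This contradicts the definition of $r$.

(ii) Filter the span of the functions $\theta_\mu(Z,w)\theta_{\mu'}(Z,w')$ by the order of vanishing
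along $w=w'$. The $j$-th graded piece embeds in $j+1$ copies of the space of sections
of a line bundle of class $2L\Theta$ on $A$, so its dimension is at most
$4L^2(j+1)$. Thus, after column operations, at least $L^4/2=k$ columns come from functions
vanishing to order at least $L/4$ along $w=w'$. By the heat equation, a derivative of order $j$ of such a
column in the second Siegel variable, taken at $Z$, involves only derivatives in $w'$ of order at most $2j$, at
the points $(w_c(Z),w_c(Z))$. So each of these columns vanishes to order at least
$L/8$.

(2) By Proposition \ref{green}(2), it suffices to prove
$\sum_v\delta_v(y,z)\leq2\log p$. Since $y\ne z$, we have $\ker\psi\ne A[r]$. Choose
$Q\in\ker\psi$ with $rQ\ne0$.

Let $v$ lie above a prime $l$, and suppose that $y,z$ are isomorphic modulo $a$,
where $|a|_v<|p|_v$. Then $\psi-r$ is an $\cO$-linear endomorphism of $A$ modulo
$a$ which kills $\alpha$. Its norm is at most $4r^2<p$, and
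$\alpha\not\equiv0\bmod a$. Hence $\psi=r$, and so $rQ\equiv0\bmod a$. As $rQ$ is a non-zero
point killed by a power of $r$, this forces $l\mid r$ and $|a|_v\geq|l|_v$. So the
finite places contribute at most $\log p+\log r$.

Let $v\mid\infty$, and let $y_0$ be a point of the upper half plane above $y$.
Every point above $z$ has the form $by_0$, where $b\in\cO$ has reduced norm $r^2$ and
$b=r+pb'$ with $0\ne b'\in\cO$. Let $\|\cdot\|$ be the Frobenius norm on $B\otimes\R$
attached to $y_0$. Since $B$ is a division algebra,
$\|b'\|^2\geq2|\mathrm{Nrd}\,b'|\geq2$. The hyperbolic cosine of the distance from $y_0$ to $by_0$ is therefore
$\|b\|^2/2r^2\geq(p/r-1)^2$. Hence $\delta_v(y,z)=0$.
\end{proof}

\section{Hecke correspondences}
\label{sec:hecke}

In this section and the next, the indices $a,b,m,n$ are positive integers prime to
$p$. On $M^B_p$, let
\begin{itemize}
\item $\la s\ra$: the automorphism $\alpha\mapsto s\alpha$, for $s\in\F_p^\times$,
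\item $T_n$: the correspondence sending a triple to the sum of its quotients by all
$\cO$-stable subgroups of order $n^2$,
\item $P(a,b):=\la b\ra^{-1}T_{ab}/ab$.
\end{itemize}
They are defined over $\Q$, commute with $\GL_2(\F_p)$, and permute the geometric components. We
have $\deg T_n\leq n^{1+o(1)}$. The transpose of $T_n$ is $T_n^*=\la n\ra^{-1}T_n$, and
\begin{equation}
\label{hecke}
T_aT_b=\sum_{c\mid(a,b),\ (c,D)=1}c\,\la c\ra T_{ab/c^2}.
\end{equation}
If $m$ is square-free and prime to $D$, it follows that
\begin{equation}
\label{TmP}
T_mP(a,b)=\sum_{m=m_1m_2m_3}\ \sum_{e\mid m_3}\frac{\mu(e)}e\,\la m_2\ra\,
m_3P\Bigl(\frac a{m_2e}\,m_3,\ \frac b{m_1e}\Bigr),
\end{equation}
where $\mu$ is the M\"obius function, and a term is omitted unless $m_2e\mid a$ and $m_1e\mid b$. Indeed, by
multiplicativity we may take $m=l$ prime. Then $T_lP(a,b)-lP(al,b)$ is $0$ if
$l\nmid ab$, is $P(a,b/l)$ if $l\mid b$, and is $\la l\ra P(a/l,b)$ if $l\mid a$.

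Let $J:=\mathrm{Pic}^0(M^B_p)$. We give $J(\Qb)\otimes\C$ the Hermitian N\'eron--Tate pairing,
with distinct components orthogonal. The $T_n$ and $\la s\ra$ are commuting normal
operators. We use the following known facts.
\begin{enumerate}[\upshape (F1)]
\item Each system of eigenvalues is $T_n\mapsto a_n(f)$, $\la s\ra\mapsto\chi_f(s)$, for
a newform $f$ of weight $2$, of level $D$, $Dp$ or $Dp^2$, and with character $\chi_f$ modulo $p$.
The corresponding part of $J$ is $\Q$-isogenous to a power of the abelian variety
$A_f$. This follows from \cite{JL}, the Eichler--Shimura relation and Faltings' isogeny theorem.
\item If $f$ occurs in $J(\Q)\otimes\C$, then $L(f,1)=0$. Indeed, $A_f(\Q)$ is finite when
$L(f,1)\ne0$, by Kato \cite[Corollary 14.3]{K} and the Galois invariance of this condition.
\end{enumerate}
Call $f$ \textit{old} if its level is $D$ or $Dp$. For $U,V,t>0$, let
\begin{itemize}
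\item $q:=Dp^2/4\pi^2$,
\item $\omega(t):=t\sum_{c\geq1,\ (c,pD)=1}e^{-ct}$,
\item $R(U,V):=\sum_{a,b}\omega(a/V+b/U)\,P(a,b)$, with eigenvalue $R_f(U,V)$ at $f$.
\end{itemize}
Uniformly in $p$, we have $0<\omega\leq1$, $\omega(t)\ll e^{-t/2}$, and $\omega(t)\gg1$ for
$t\leq2$. As $t\to0$ and $p\to\infty$, $\omega(t)$ tends to $\omega_0:=\prod_{l\mid D}(1-1/l)$.

\begin{lem}
\label{afe}
Suppose that $f$ occurs in $J(\Q)\otimes\C$, and that $q^{1-\kappa}\leq UV\leq q^{1+\kappa}$ with $0<\kappa<1$.
\begin{enumerate}[\upshape (1)]
\item If $f$ is not old, then $R_f(U,V)+R_f(q/V,q/U)=0$.
\item If $f$ is old, then $R_f(U,V)\ll p^\kappa(\log p)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi(V):=\sum_{j\geq1}a_j(f)j^{-1}e^{-j/V}$, and let $\phi_0$ be the same sum over $p\nmid j$.
A dot denotes $V\,d/dV$. By (\ref{hecke}),
$$R_f(U,V)=\dot\phi_0(V)\overline{\phi_0(U)}+\phi_0(V)\overline{\dot\phi_0(U)}.$$
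Let $4\pi^2q_f$ be the level of $f$. The functional equation gives
$L(f,1)=\phi(V)+w\,\overline{\phi(q_f/V)}$ for all $V$, where $|w|=1$. By (F2),
\begin{equation}
\label{fe}
\phi(V)=-w\,\overline{\phi(q_f/V)},\qquad\dot\phi(V)=w\,\overline{\dot\phi(q_f/V)}.
\end{equation}

(1) Here $q_f=q$ and $a_p(f)=0$, so $\phi_0=\phi$. The assertion follows from (\ref{fe}).

(2) If the level is $D$, then $\phi,\dot\phi$ are bounded by (\ref{fe}), and so are $\phi_0,\dot\phi_0$.
Suppose that the level is $Dp$, and put $\beta(V):=\min(V,p/V)^{1/2}$. The Weil bound for $a_j(f)$ and
(\ref{fe}) give $\phi(V),\dot\phi(V)\ll\beta(V)\log p$. We have
$\phi_0(V)=\phi(V)-a_p(f)p^{-1}\phi(V/p)$ and $|a_p(f)|\leq\sqrt p$. So $\phi_0(V),\dot\phi_0(V)\ll\beta_0(V)\log p$, where
$$\beta_0(V):=\beta(V)+p^{-1/2}\beta(V/p).$$
If $UV=p^2$ and, say, $U\leq p$, then
$$\beta_0(U)\beta_0(V)\leq2\beta(U)\bigl((U/p)^{1/2}+p^{-1/2}\beta(U)\bigr)\leq4.$$
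The general case follows from $\beta_0(tV)\leq\max(t,1/t)^{1/2}\beta_0(V)$.
\end{proof}

\section{The case where $A$ has no complex multiplication}
\label{sec:noncm}

This section is devoted to:

\begin{prop}
\label{noncm}
Let $0<\delta<1/2$. For all sufficiently large $p$, every non-CM point of $M^B_p$
has degree greater than $p^{2-\delta}$.
\end{prop}

Assume that this is false. For infinitely many $p$, we then have
\begin{itemize}
\item $x=(A,i,\alpha)$: a non-CM point of $M^B_p$ of degree $d\leq p^{2-\delta}$.
\end{itemize}
Limits and the symbol $o(1)$ refer to this sequence of primes. Put
$$\kappa:=\delta/100,\qquad\vartheta:=\kappa/100.$$
We begin by moving $x$ in its isogeny class, following Elkies \cite{E}.

\begin{lem}
\label{center}
We may choose $x$ so that there is a set $\cK$ of $p^{o(1)}$ square-free integers with the
following property. If $n\leq p^4$, then there is at most one $\cO$-stable subgroup of $A$
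of order $n^2$ whose quotient is isomorphic to a Galois conjugate of $(A,i)$. There is none unless the
square-free part of $n$ lies in $\cK$, and the quotient depends only on that part.
\end{lem}

\begin{proof}
Since $\End_\cO(A)=\Z$, the isomorphism classes of pairs isogenous to $(A,i)$ form
a restricted product over the primes $l$. The factor at $l\nmid D$ is the vertex set of a tree, and the factor at
$l\mid D$ has two elements. Between two such pairs, all $\cO$-linear
isogenies are multiples of a primitive one.

Let $K$ be the field of $x$, and let $\mathcal G\subseteq\Gal(\Qb/\Q)$ be the stabilizer of the
isogeny class. It acts on each tree with finite orbits, so it stabilizes a vertex or an edge.
For almost all $l$ it fixes the vertex of $A$, and we choose that vertex. For the other
$l\nmid pD$, choose the stable vertex, or an end of the stable edge. At $l\mid pD$, keep
the coordinate of $A$. The group $\Gal(\Qb/K)$ fixes $A$, so it inverts no edge and fixes all the
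chosen coordinates. They therefore define a quotient of $A$ by a $K$-rational subgroup of order
prime to $p$. Replace $x$ by this quotient. Its degree does not increase.

For $\sigma\in\mathcal G$, let $k(\sigma)$ be the prime-to-$p$ part of the norm of a primitive isogeny
$A\to A^\sigma$. It is now square-free, and it determines the coordinates of $A^\sigma$
away from $p$. So the required property holds with
$\cK:=\{k(\sigma)\mid k(\sigma)\leq p^4\}$.

The map $k:\mathcal G\to\Q^\times/\Q^{\times2}$ is a homomorphism which is trivial on
$\Gal(\Qb/K)$. Its image has order at most $p^2$. Hence there is a set of
$O(\log p)$ primes such that $k(\sigma)$ is determined by which of them divide it. An integer
up to $p^4$ has $O(\log p/\log\log p)$ prime factors. Counting subsets of this size
gives $\sharp\cK=p^{o(1)}$.
\end{proof}

Let $E$ be the sum of the $d$ conjugates of $x$, and let $h:=h(x)$. By Proposition
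\ref{height} and (\ref{mumford}),
\begin{equation}
\label{big}
\la x,x\ra\gg h\gg p^\delta.
\end{equation}
We extend $\la\ ,\ \ra$ bilinearly to divisors. For a real linear combination $t$ of the
correspondences $\la s\ra T_n$ with $n\leq p^4$, let
\begin{itemize}
\item $\tau(t)$: the multiplicity of $x$ in $tE$,
\item $\Lambda(t):=\la tE,x\ra/\la x,x\ra$,
\item $\nu(t):=\tau(t)-\Lambda(t)+p^{-2-\delta/2}\deg t$.
\end{itemize}
Call $t$ \textit{effective} if its coefficients are non-negative. By Galois invariance,
$\la tE,x\ra=\la tE,E\ra/d$. Decomposing $[E]\in J(\Q)\otimes\C$ into eigenvectors gives
\begin{equation}
\label{spectral}
\Lambda(t)=\sum_f\rho_f\,t_f,\qquad\rho_f\geq0,
\end{equation}
where $t_f$ is the eigenvalue of $t$ at $f$. From now on, all sums over $(a,b)$, including the one
defining $R(U,V)$, are restricted to $ab\leq q^{1+2\kappa}$.

\begin{lem}
\label{three}
The following hold uniformly in $s\in\F_p^\times$.
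\begin{enumerate}[\upshape (1)]
\item If $t$ is effective, then $\nu(t)\geq0$.
\item If $m\leq q^\kappa$ and $q^{1-\kappa}\leq UV\leq q^{1+\kappa}$, then
$$\Lambda\bigl(\la s\ra T_m\,(R(U,V)+R(q/V,q/U))\bigr)=o(1).$$
\item $\sum_{a,b\leq q^\kappa}\nu(\la s\ra P(a,b))=o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The divisor $\la s\ra T_nE$ has $d\deg T_n/(p-1)$ points $z$ on the component of $x$.
Each satisfies $h(z)\leq h+\log n\ll h$. By (\ref{mumford}) and (\ref{big}), those with $z\ne x$
contribute at most $Cdp^{-4}\deg T_n\leq p^{-2-\delta/2}\deg T_n$ to $\Lambda(\la s\ra T_n)$. This proves (1).
In particular, $\sum_f\rho_f\leq2$.

(2) First we show
\begin{equation}
\label{old}
\sum_{f\text{ old}}\rho_f\ll p^{-\delta}.
\end{equation}
For each of the $p+1$ lines in $\F_p^2$, consider the average over the subgroup of
$\GL_2(\F_p)$ fixing that line pointwise. This subgroup has order $p(p-1)$. Let $\Pi$ be the sum of
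these projectors. It is central and positive semi-definite. If $f$ is old, then every irreducible
representation of $\GL_2(\F_p)$ in its eigenspace is a constituent of a principal series
$\mathrm{Ind}(\chi,1)$. Such a representation has dimension at most $p+1$, and
each projector is non-zero on it. Taking traces shows that $\Pi\geq1$ there. So the left
side of (\ref{old}) is at most $\la\Pi E,x\ra/\la x,x\ra$.

An element $\gamma\ne1$ lies in at most one of the subgroups, and $x$ occurs in $\gamma E$ for
at most $2d$ elements $\gamma$. As in (1), we get
$$\frac{\la\Pi E,x\ra}{\la x,x\ra}\leq\frac{p+1+2d}{p(p-1)}+C(p+1)\frac d{p^4}\ll p^{-\delta}.$$

Now use (\ref{spectral}). By the decay of $\omega$, the terms with $ab>q^{1+2\kappa}$ are negligible. By Lemma
\ref{afe}, only old forms remain, and they contribute at most
$p^{-\delta}\cdot m^{1/2}p^{\kappa+o(1)}=o(1)$.

(3) Let $n\leq q^{2\kappa}$, and let $z\ne x$ be a point of $\la s\ra T_nE$ on the component of $x$. We
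bound $-\la z,x\ra$ by (\ref{NT}) and Proposition \ref{pair}. The points with $r(x,z)=p$
contribute at most $Cdp^{-2}\deg T_n\leq Cp^{-\delta}\deg T_n$ to $\nu(\la s\ra T_n)$. Each of the other points contributes at most
$C(p^{-1/4}+h^{-1}\log p)\ll p^{-\delta/2}$.

We count the latter points. If $z$ is a quotient of a conjugate $x^\sigma$ and $r=r(x,z)<p$, then there is an isogeny
$A\to A^\sigma$ of norm $nr^2\leq p^4$. By Lemma \ref{center}, the pair underlying $x^\sigma$ lies in one of $p^{o(1)}$
isomorphism classes. So the pair underlying $z$ lies in one of $p^{o(1)}\deg T_n$ classes. This pair
determines $z$, because it determines $\psi/r$ up to sign. Finally, $z$ has multiplicity at most
$\deg T_n$. Hence $\nu(\la s\ra T_n)\leq n^2p^{-\delta/2+o(1)}$, and the sum in (3) is at most
$p^{8\kappa-\delta/2+o(1)}$.
\end{proof}

Next we pass to a limit on the logarithmic scale. Fix a non-principal ultrafilter on our
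sequence of primes, and take all limits along it. We use the following notions.
\begin{itemize}
\item $\cS$ is the group of sequences $s=(s_p)$ with $s_p\in\F_p^\times$.
\item A \textit{multiplier} is a sequence of integers $m=l_1\cdots l_k\leq q^\vartheta$, with $k\geq0$ fixed. Here the
$l_j$ are distinct primes which divide neither $pD$ nor any element of $\cK$, and
$\lim\log l_j/\log q>0$.
\item $\ul m:=\lim\log m/\log q$.
\item $\cT:=\{(\xi,\eta)\in\R^2\mid\xi\geq0,\ \eta\geq0,\ \xi+\eta\leq1-\kappa\}$.
\item $Q(\xi,\eta):=(-\infty,\xi]\times(-\infty,\eta]$.
\end{itemize}
Identities in the real variables $\xi,\eta$ are understood to hold when each variable avoids a suitable countable set.

\begin{lem}
\label{limit}
There are finite positive measures $\beta_{m,s}$ on $\cT$, for all multipliers $m$ and $s\in\cS$, and
numbers $t_s\in[0,1]$, with the following properties. Put
$\tilde\beta_{1,s}:=\beta_{1,s}-t_s\delta_{(0,0)}$, put $\tilde\beta_{m,s}:=\beta_{m,s}$ for $m\ne1$, and put
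$Z_{m,s}(\xi,\eta):=\tilde\beta_{m,s}(Q(\xi,\eta))$.
\begin{enumerate}[\upshape (1)]
\item We have $\beta_{1,s}(\cT)\leq C/\kappa$ and $\beta_{1,s}(\{(0,0)\})=0$ for all $s$, and $t_s=1$ for some $s$.
\item We have
$$\sum_{m=m_1m_2m_3}Z_{m_3,\,sm_2}(\xi-\ul{m_1},\ 1-\xi-\ul{m_2})=0.$$
\end{enumerate}
\end{lem}

\begin{proof}
By transposition and Lemma \ref{center}, $\tau(\la s\ra T_n)\leq1$, and it is zero unless $n$ is a square times an element of $\cK$.
For each fixed $c>0$ and each multiplier $m\ne1$, it follows that
\begin{equation}
\label{tau}
\sum_{ab\geq p^c}\tau(\la s\ra P(a,b))\leq p^{-c/2+o(1)},\qquad
\sum_{a,b}\tau(\la s\ra\,mP(am,b))\leq\frac{p^{o(1)}}m=o(1).
\end{equation}
In the second sum, only terms with $m^2\mid abm$ occur. Let
$$\Xi:=\max_{s\in\F_p^\times}\sum_{a,b}\tau(\la s\ra P(a,b))\geq1,\qquad
t_s:=\lim\Xi^{-1}\sum_{a,b}\tau(\la s\ra P(a,b)).$$
Then $t_s=1$ for some $s$. Let $\beta^{(p)}_{m,s}$ be the measure that gives the mass
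$\Xi^{-1}\nu(\la s\ra\,mP(am,b))$ to the point $(\log b/\log q,\ \log a/\log q)$. It is positive by
Lemma \ref{three}(1). Its total mass is at most a power of $p$, by (\ref{spectral}).

Let $1\leq\xi+\eta<1+\kappa$, $U=q^\xi$ and $V=q^\eta$. Let $t$ be the effective correspondence in
Lemma \ref{three}(2). Then $\deg t\leq q^{1+3\kappa+o(1)}=o(p^{2+\delta/2})$. By (\ref{TmP}) and
(\ref{tau}), $\tau(t)\leq2^{k+1}\Xi+o(1)$. So $\nu(t)\leq2^{k+1}\Xi+o(1)$. Since
$T_mP(a,b)-mP(am,b)$ is effective and $\omega\gg1$ on $(0,2]$, we obtain
\begin{equation}
\label{bounded}
\beta^{(p)}_{m,s}(Q(\xi,\eta))\leq C2^k.
\end{equation}
Hence $\beta^{(p)}_{m,s}$ has a vague limit $\beta_{m,s}$ on the half plane $\xi+\eta<1+\kappa$. Define $Z_{m,s}$ there as in the statement, and put
$$W(\xi,\eta):=\sum_{m=m_1m_2m_3}Z_{m_3,\,sm_2}(\xi-\ul{m_1},\ \eta-\ul{m_2}).$$
For $|\xi+\eta-1|<\kappa$, we have
$$\lim\ -\Xi^{-1}\Lambda\bigl(\la s\ra T_mR(q^\xi,q^\eta)\bigr)=\omega_0W(\xi,\eta).$$
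To see this, replace $-\Lambda$ by $\nu-\tau$, with an error $o(1)$, and expand by (\ref{TmP}). At a positive distance from the
boundary of the relevant quadrant, the weight $\omega$ tends to $\omega_0$ on the inside, and is smaller than any power of
$p$ on the outside. The terms with $e>1$ tend to zero, by (\ref{bounded}) and the factor $1/e$. By
(\ref{tau}), $\tau$ contributes only the Dirac masses at the origin, in the terms with $m_3=1$.

Lemma \ref{three}(2) now gives
$$W(\xi,\eta)+W(1-\eta,1-\xi)=0.$$
Taking $\eta=1-\xi$ gives (2). Moreover, if $1<\xi+\eta<1+\kappa$, then
$$W(\xi,\eta)-W(\xi,1-\xi)-W(1-\eta,\eta)+W(1-\eta,1-\xi)=0.$$
The left side is a sum of masses of translates of the square $(1-\eta,\xi]\times(1-\xi,\eta]$. None of
them contains the origin, so every term is non-negative. One term is the $\beta_{m,s}$-mass of
the square itself, which therefore vanishes. The interiors of these squares cover the strip
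$|\xi+\eta-1|<\kappa$. So $\beta_{m,s}$ is supported on $\cT$.

Finally, $\cT$ is covered by the interiors of $O(1/\kappa)$ quadrants $Q(\xi,1-\xi)$. So (1) follows from (\ref{bounded}) and
Lemma \ref{three}(3).
\end{proof}

\noindent
\textit{Proof of Proposition \ref{noncm}}.\ \
Let $F_{m,s}(\xi):=\tilde\beta_{m,s}((-\infty,\xi]\times\R)$. If $\xi+\eta>1-\kappa$, then no point of $\cT$
exceeds $(\xi,\eta)$ in both coordinates. Hence
$Z_{1,s}(\xi,\eta)=F_{1,s}(\xi)-\tilde\beta_{1,s}(\R\times(\eta,\infty))$. Lemma \ref{limit}(2) with $m=1$ gives
\begin{equation}
\label{sep}
\tilde\beta_{1,s}(\R\times(\eta,\infty))=F_{1,s}(1-\eta),\qquad
Z_{1,s}(\xi,\eta)=F_{1,s}(\xi)-F_{1,s}(1-\eta).
\end{equation}
In particular, $F_{1,s}=0$ on $(-\infty,\kappa)$. As $F_{1,s}$ is non-decreasing on $[0,\infty)$, we have
$0\leq F_{1,s}\leq C/\kappa$. We claim:
\begin{description}
\item
\textit{If every $F_{1,s}$ vanishes on $(-\infty,\xi_0)$, then every $F_{1,s}$ vanishes on
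$(-\infty,\xi_0+\vartheta)$.}
\end{description}
Granting this, all the $F_{1,s}$ are zero. By (\ref{sep}), $\tilde\beta_{1,s}$ is then concentrated at the
origin and has total mass zero. Thus $\beta_{1,s}(\{(0,0)\})=t_s$ for all $s$, contrary to Lemma
\ref{limit}(1).

We prove the claim. Fix $k\geq2$ and put $u:=\vartheta/k$. Only $p^{o(1)}$ primes are excluded in the
definition of a multiplier, so there is a multiplier $l_1\cdots l_k$ with all $\ul{l_j}=u$. Let $m\ne1$ be a
product of some of the $l_j$.

For $\xi<\xi_0-\vartheta$, the terms with $m_3=1$ in Lemma \ref{limit}(2) vanish by (\ref{sep}). The other
terms are non-negative. So $Z_{m,s}(\xi,1-\xi)=0$. Letting $\xi$ vary, we see that $\beta_{m,s}$ is supported where
the first coordinate is at least $\xi_0-\vartheta$. There, the second coordinate is at most
$1-\kappa-\xi_0+\vartheta$. Consequently, if
$$\xi\leq\xi_0+\kappa-2\vartheta=\xi_0+98\vartheta,$$
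then the second argument of $Z_{m_3,sm_2}$ in Lemma \ref{limit}(2) imposes no condition when $m_3\ne1$. Using
(\ref{sep}) for $m_3=1$, we get
\begin{equation}
\label{Frel}
\sum_{m=m_1m_2m_3}F_{m_3,\,sm_2}(\xi-\ul{m_1})=\sum_{m_2\mid m}F_{1,\,sm_2}(\xi+\ul{m_2})
\end{equation}
in this range.

Regard $F_m$ as a function of $(s,\xi)$. Let $\sL$ be the operator that replaces $\xi$ by $\xi-u$, and let $[l]$ be
the one that replaces $s$ by $sl$. Then (\ref{Frel}) reads
$$\sum_{m_3\mid m}\ \prod_{l\mid m/m_3}(\sL+[l])\,F_{m_3}=\prod_{l\mid m}(1+[l]\sL^{-1})\,F_1.$$
We apply M\"obius inversion, which only uses these identities at smaller values of $\xi$. For $m=l_1\cdots l_k$ it yields, in the same range,
$$F_m=\prod_{l\mid m}(1+[l]\sL^{-1}-\sL-[l])\,F_1=(1-\sL)^k\,\Phi,\qquad
\Phi:=\prod_{l\mid m}(1+[l]\sL^{-1})\,F_1.$$
Here $F_m\geq0$ and $F_1\leq\Phi\leq2^kC/\kappa$. Both $F_m$ and $\Phi$ vanish for $\xi<\xi_0-\vartheta$. Therefore
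$$\Phi_s(\xi)=\sum_{j\geq0}\binom{j+k-1}{k-1}F_{m,s}(\xi-ju).$$
Let $\xi<\xi_0+\vartheta$. Then only the terms with $j<2k$ can be non-zero. In the same formula for $\Phi_s(\xi+50\vartheta)$, the
coefficient of $F_{m,s}(\xi-ju)$ is larger by the factor
$$\prod_{j'=1}^{k-1}\Bigl(1+\frac{50k}{j+j'}\Bigr)\geq16^{k-1}.$$
Hence
$$F_{1,s}(\xi)\leq\Phi_s(\xi)\leq16^{1-k}\,\Phi_s(\xi+50\vartheta)\leq16^{1-k}\,2^kC/\kappa.$$
The function $F_{1,s}$ is monotone and does not depend on $k$. Letting $k\to\infty$ proves the claim.
\qed

\section{The case where $A$ has complex multiplication}
\label{sec:cm}

\begin{prop}
\label{cm}
Every CM point of $M^B_p$ has degree at least $(p-1)^2/6$, and some CM point has degree $O(p^2)$.
\end{prop}

\begin{proof}
Let $x=(A,i,\alpha)$ be a CM point. Then $\mathfrak o:=\End_\cO(A)$ is an order in an imaginary
quadratic field $k$, and $\mathfrak o/p\mathfrak o$ acts faithfully on $A[p]$. By Shimura's reciprocity
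law \cite{Sh}, $k(x)$ is the class field of $k$ attached to the group of units of
$\mathfrak o\otimes\widehat\Z$ which are congruent to $1$ modulo $p$. So
$$[k(x):k]=\sharp\mathrm{Pic}(\mathfrak o)\cdot\sharp(\mathfrak o/p\mathfrak o)^\times/\sharp\mathfrak o^\times.$$
This gives the lower bound. For the upper bound, take $(A,i)$ independent of $p$.
\end{proof}

Propositions \ref{noncm} and \ref{cm} together give Theorem \ref{main'}.

\medskip\noindent
\textit{Proof of Theorem \ref{main}}.\ \
By decreasing the constant, we may assume that $p$ is large. Since $A[p]\subseteq A(K)$, all
endomorphisms of $A$ are defined over $K$ (see \cite{Si}). The commutant of $B$ in
$\End(V_pA)$ is isomorphic to $\mathrm M_2(\Q_p)$. Its elements preserving $T_pA$ form an
order, which is contained in a maximal order $\mathcal R$. The image of $\Gal(\overline K/K)$ lies in
$1+p\mathcal R$.

The lattices $\cO\mathcal R\,T_pA$ and $\cO\,T_lA$ ($l\ne p$) are Galois stable, and they coincide with the Tate
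modules of $A$ at almost all primes. So they define an abelian surface $A'$ over $K$, isogenous to $A$, with an action of
$\cO$ and with $A'[p]\subseteq A'(K)$. This gives a point of $M^B_p(K)$, and Theorem \ref{main'} applies.
\qed

\end{document}
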